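\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\textup{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Polygons of unit area and sets of large finite measure]{Polygons of unit area with vertices in planar sets of large finite measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every planar set whose Lebesgue measure exceeds an absolute constant contains, for each $n\geq3$, the vertices of a cyclic $n$-gon of area $1$. The case $n=3$ answers a question of Erd\H{o}s, and the case $n=4$ removes the assumption of infinite measure from a theorem of Kova\v{c} and Predojevi\'{c}. We also show that no such constant exists for right triangles, isosceles triangles, or isosceles trapezoids.
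\end{abstract}

\maketitle


\section{Introduction}
Erd\H{o}s noticed that a measurable planar set of infinite measure always contains three points spanning a triangle of area $1$. In \cite[p.~323--324]{Erd83} he asked, reporting on discussions with Mauldin, which other polygons can take the place of the triangle. Kova\v{c} and Predojevi\'{c} \cite{KP24} proved that cyclic quadrilaterals can, while convex polygons with congruent sides cannot. Koizumi \cite{Koi25} then gave positive answers for right triangles, isosceles triangles, and isosceles trapezoids.

All of these positive results use points of the set that are arbitrarily far apart, so they say nothing about bounded sets. Already for triangles, Erd\H{o}s asked repeatedly \cite[p.~122--123]{Erd78}, \cite[p.~323]{Erd83} whether a large finite measure is enough. We take the wording from \cite{BK26}:
\begin{quote}
\emph{Is it true that there is an absolute constant $C$ so that, if $A\subseteq\R^2$ has area greater than $C$, then $A$ contains the vertices of a triangle of area $1$?}
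\end{quote}
The question also appears in \cite[Problem G13]{CFG91}, in Mauldin's surveys \cite{Mau02,Mau13}, and as Problem \#352 in \cite{EP}. Our main result answers it affirmatively, and it does so for cyclic polygons with any number of vertices.

\begin{theorem}\label{thm:cyclic}
There is an absolute constant $C_0$ such that every measurable planar set $\cS$ of Lebesgue measure greater than $C_0$ contains, for every integer $n\geq3$, the vertices of a cyclic $n$-gon of area $1$.
\end{theorem}

Here a cyclic $n$-gon is the convex hull of $n$ distinct points of a circle. The case $n=3$ is the statement that Erd\H{o}s asked for, and the case $n=4$ strengthens \cite[Theorem 1]{KP24}. By scaling, $\cS$ contains the vertices of cyclic $n$-gons of every area in the interval $(0,\area(\cS)/C_0)$. Disks show that this range is optimal up to the value of the constant.

The core of the proof is a statement about triangles, which holds for two sets at once.

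\begin{theorem}\label{thm:triangles}
There is an absolute constant $C_0$ with the following property. If measurable sets $\cA,\cB\subseteq\R^2$, not necessarily disjoint, satisfy
\[ \area(\cA)\area(\cB)>C_0^2, \]
then some triangle of area $1$ has two vertices in one of these sets and the third vertex in the other.
\end{theorem}

Theorem \ref{thm:cyclic} holds with the constant from Theorem \ref{thm:triangles}. There is also a consequence in higher dimensions.

\begin{corollary}\label{cor:simplices}
For $d\geq2$, every measurable subset of $\R^d$ of Lebesgue measure greater than $C_d:=2^{d-3}d!\,C_0$ contains the vertices of a simplex of volume $1$.
\end{corollary}

Isosceles trapezoids are cyclic, so one might hope to derive the case $n=4$ of Theorem \ref{thm:cyclic} from a finite-measure version of Koizumi's results. However, none of his three configurations admits such a version.

\begin{theorem}\label{thm:special}
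There exist bounded open planar sets of arbitrarily large measure that do not contain the vertices of any right triangle, isosceles triangle, or isosceles trapezoid of area $1$.
\end{theorem}

We do not determine the best constant in Theorem \ref{thm:cyclic}. The open disk circumscribed about an equilateral triangle of area $1$ shows that $C_0\geq4\pi/\sqrt{27}$, and Erd\H{o}s suspected that this is the true threshold for triangles. That sharper conjecture remains open. Our proof is effective, but it would give a much larger number, which we have not computed.


\subsection{Earlier work}
Freiling and Mauldin showed that a set of measure greater than $4\pi/\sqrt{27}$ contains the vertices of a triangle of area \emph{greater} than $1$, and they verified the sharp conjecture for unions of at most three convex sets; see \cite{Mau02,Mau13}. For a general measurable set $\cS\subseteq[0,R]^2$ with no triangle of area $1$, the best previous bound known to us is
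\[ \area(\cS)=O\biggl(R^2\Bigl(\frac{\log\log R}{\log R}\Bigr)^{1/2}\biggr), \]
due to Bulj and Kova\v{c} \cite[Theorem 2]{BK26}. It improved on a bound $o(R^2)$, which they derived from a remark of Graham \cite{Gra80}. Theorem \ref{thm:cyclic} replaces these bounds by $O(1)$.

Several ingredients of our proof are borrowed. Splitting a counting form into a smoothed part and an oscillatory part goes back to Bourgain \cite{Bou86}. Bulj and Kova\v{c} \cite{BK26} localized such forms to windows and used Plancherel's theorem to sum over the area-preserving dilations $(x,y)\mapsto(\lambda x,y/\lambda)$. The smoothing of generalized Radon transforms, which underlies Lemma \ref{lm:smoothing}, is a standard tool for areas determined by fractal sets; see \cite{GIT22,PP26}. Our average over slopes is the computation from Kaufman's proof of Marstrand's projection theorem \cite{Kau68}. Perturbing a triangle near density points is the idea of \cite{KP24}, and thickened lattices like the one behind Theorem \ref{thm:special} were used by Falconer \cite{Fal85}.

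The new step is to work in one thin tube at a time, with one vertex of the triangle fixed. If there are no triangles of area $1$, then a single point of $\cB$ at one end of the tube forces $\cA$ to oscillate across the other end, by an amount comparable to the measure of $\cA$ there. Only frequencies nearly perpendicular to the tube take part in this oscillation. For this reason, the contributions of tubes of all positions, slopes, and lengths can be added up with no loss.


\subsection{Notation}
We write $\area(\cS)$ for the Lebesgue measure of a planar set $\cS$ and $\mathbf{1}_{\cS}$ for its indicator function. The open disk with center $P$ and radius $r$ is $\cD_r(P)$. The relation $X\lesssim Y$ means that $X\leq CY$ for an absolute constant $C$, and subscripts indicate parameters on which $C$ may depend.

Fourier transforms are normalized to be unitary. For a function $g$ on $\R^2$, the full transform and the transform in the second variable are
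\[ \widehat{g}(\xi,\eta):=\frac{1}{2\pi}\int_{\R^2}g(x,y)e^{-i(x\xi+y\eta)}\dd x\dd y,
\qquad \widetilde{g}(x,\eta):=\frac{1}{\sqrt{2\pi}}\int_{\R}g(x,y)e^{-iy\eta}\dd y. \]
Partial derivatives are denoted by $\partial_1$ and $\partial_2$. We abbreviate $\ang{\eta}:=(1+\eta^2)^{1/2}$ and recall Peetre's inequality
\begin{equation}\label{eq:peetre}
\ang{\eta}^{\sigma}\lesssim_\sigma\ang{\theta}^{\sigma}\ang{\eta-\theta}^{|\sigma|}\quad\text{for }\eta,\theta,\sigma\in\R.
\end{equation}


\section{Proof of Theorem \ref{thm:cyclic}}
In this section we assume Theorem \ref{thm:triangles}. Let $\area(\cS)>C_0$ and fix $n\geq3$. Almost every point of $\cS$ is a Lebesgue density point of $\cS$. Taking both $\cA$ and $\cB$ to be the set of these points, we obtain a triangle $\triangle ABC$ of area $1$ whose vertices are density points of $\cS$. Choose $\varepsilon>0$ so small that
\begin{equation}\label{eq:density}
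\area\bigl(\cD_{2\varepsilon}(Q)\setminus\cS\bigr)<\frac{\pi\varepsilon^2}{n}\quad\text{for each }Q\in\{A,B,C\}.
\end{equation}

Add to $A,B,C$ another $n-3$ distinct points of their circumcircle, all close to $C$. The area of the resulting cyclic $n$-gon tends to $1$ as the new points approach $C$, so a homothety with center $C$ and ratio close to $1$ makes it exactly $1$. In this way we find a cyclic $n$-gon of area $1$ whose vertices $P_1,\ldots,P_n$ all lie in $\cD_\varepsilon(A)\cup\cD_\varepsilon(B)\cup\cD_\varepsilon(C)$.

By \eqref{eq:density}, for each $j$ the vectors $v\in\cD_\varepsilon(0)$ with $P_j+v\notin\cS$ form a set of measure less than $\pi\varepsilon^2/n$. These $n$ sets cannot cover $\cD_\varepsilon(0)$. Hence some translate of the polygon has all of its vertices in $\cS$, which proves Theorem \ref{thm:cyclic}.

The same argument finds a trapezoid of area $1$ in $\cS$, if we instead cut off the vertex $C$ by a nearby line parallel to $AB$.

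\begin{proof}[Proof of Corollary \ref{cor:simplices}]
We use induction on $d$, the case $d=2$ being known. Let $d\geq3$, and note that $C_d=2dC_{d-1}$. By inner regularity we may assume that the set is compact. Let $L>0$ be the difference between the largest and the smallest value of the last coordinate on the set. By Fubini's theorem, some hyperplane on which this coordinate is constant meets the set in $(d-1)$-dimensional measure greater than $2dC_{d-1}/L$. Some point $P$ of the set is at distance $h\geq L/2$ from that hyperplane. The measure of the section exceeds $(d/h)C_{d-1}$, so by the rescaled induction hypothesis it contains the vertices of a $(d-1)$-dimensional simplex of volume $d/h$. Together with $P$ they span a simplex of volume $1$.
\end{proof}


\section{Proof of Theorem \ref{thm:triangles}}
We begin with a form that counts triangles of area $1$ having one vertex at the origin. Put $\Omega:=(1/2,5)\times\R$. For real functions $G,H\in\textup{L}^2(\R^2)$ that vanish outside $\Omega$, define
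\begin{equation}\label{eq:form}
\Lambda(G,H):=\int_0^\infty\!\!\int_0^\infty\!\!\int_{\R}G(x,xs)\,H\Bigl(x',x's+\frac{2}{x}\Bigr)\dd s\dd x\dd x'.
\end{equation}
The vectors $(x,xs)$ and $(x',x's+2/x)$ have determinant $2$, so these two points and the origin do span a triangle of area $1$. By the Cauchy--Schwarz inequality, the integral converges absolutely and $|\Lambda(G,H)|\lesssim\|G\|_{\textup{L}^2}\|H\|_{\textup{L}^2}$.

We need a bound in terms of a weaker norm,
\[ \|g\|_{*}:=\biggl(\int_{\R^2}|\widehat{g}(\xi,\eta)|^2\,\frac{\ang{\eta}^{3/2}}{\xi^2+\ang{\eta}^2}\dd\xi\dd\eta\biggr)^{1/2}. \]
This norm is invariant under translations and under the reflection $(x,y)\mapsto(-x,y)$. Its weight decays outside the cone $|\xi|\leq\ang{\eta}$, and in particular
\begin{equation}\label{eq:weight}
\int_{\R}\frac{\ang{\eta}^{3/2}}{\xi^2+\ang{\eta}^2}\dd\xi=\pi\ang{\eta}^{1/2}.
\end{equation}

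\begin{lemma}\label{lm:smoothing}
Let $a,b\in\textup{C}_c^\infty(\Omega)$ be real. Then all real $g,h\in\textup{L}^2(\R^2)$ satisfy
\[ |\Lambda(ag,bh)|\lesssim_{a,b}\|g\|_*\|h\|_*. \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lm:smoothing}]
Both sides are continuous on $\textup{L}^2\times\textup{L}^2$, so we may assume that $g$ and $h$ are Schwartz functions. We first prove the estimate for the larger norm
\[ \|g\|_{\circ}:=\biggl(\int_{\R^2}|\widehat{g}(\xi,\eta)|^2\ang{\eta}^{-1/2}\dd\xi\dd\eta\biggr)^{1/2}
=\biggl(\int_{\R^2}|\widetilde{g}(x,\eta)|^2\ang{\eta}^{-1/2}\dd x\dd\eta\biggr)^{1/2}. \]

Take real $G,H\in\textup{C}_c^\infty(\Omega)$. Plancherel's theorem in the variable $s$ gives
\begin{equation}\label{eq:formfourier}
\Lambda(G,H)=\int_{\R}\biggl(\int_{1/2}^5\int_{1/2}^5 e^{2i\mu/(xx')}\,\overline{\widetilde{G}\Bigl(x,\frac{\mu}{x}\Bigr)}\,\widetilde{H}\Bigl(x',\frac{\mu}{x'}\Bigr)\frac{\textup{d}x\dd x'}{xx'}\biggr)\dd\mu.
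\end{equation}
For $\alpha,\beta\in\textup{L}^2([1/5,2])$ we have
\[ \biggl|\int_{1/5}^2\int_{1/5}^2 e^{2i\mu rr'}\alpha(r)\beta(r')\dd r\dd r'\biggr|\lesssim\ang{\mu}^{-1/2}\|\alpha\|_{\textup{L}^2}\|\beta\|_{\textup{L}^2}. \]
For $|\mu|\leq1$ this is the Cauchy--Schwarz inequality. For $|\mu|>1$, the integral in $r'$ is a constant multiple of $\widehat{\beta}(-2\mu r)$, whose $\textup{L}^2(\R)$ norm in $r$ equals $|2\mu|^{-1/2}\|\beta\|_{\textup{L}^2}$. After the substitution $r=1/x$, $r'=1/x'$, the inner double integral in \eqref{eq:formfourier} is therefore at most a constant times
\[ \ang{\mu}^{-1/2}\biggl(\int_{1/2}^5\Bigl|\widetilde{G}\Bigl(x,\frac{\mu}{x}\Bigr)\Bigr|^2\dd x\biggr)^{1/2}\biggl(\int_{1/2}^5\Bigl|\widetilde{H}\Bigl(x,\frac{\mu}{x}\Bigr)\Bigr|^2\dd x\biggr)^{1/2}. \]
The Cauchy--Schwarz inequality in $\mu$ and the substitution $\mu=x\eta$ now yield $|\Lambda(G,H)|\lesssim\|G\|_\circ\|H\|_\circ$. Moreover, $\|ag\|_\circ\lesssim_a\|g\|_\circ$, by \eqref{eq:peetre} and Young's convolution inequality. Thus,
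\begin{equation}\label{eq:circcirc}
|\Lambda(ag,bh)|\lesssim_{a,b}\|g\|_\circ\|h\|_\circ\quad\text{for all real }a,b\in\textup{C}_c^\infty(\Omega).
\end{equation}

Next, we observe that the form allows horizontal derivatives to be exchanged for vertical ones. Changing the variable $s$ in \eqref{eq:form} in two different ways, we get
\begin{align*}
\Lambda(G,H)&=\int_{\Omega}H(x',y')\biggl(\int_0^\infty G\Bigl(x,\frac{xy'-2}{x'}\Bigr)\dd x\biggr)\frac{\textup{d}x'\dd y'}{x'}\\
&=\int_{\Omega}G(x,y)\biggl(\int_0^\infty H\Bigl(x',\frac{x'y+2}{x}\Bigr)\dd x'\biggr)\frac{\textup{d}x\dd y}{x}.
\end{align*}
Each inner integral is taken along a line, and the derivative of a test function along that line integrates to zero. With $\kappa(x,y):=y/x$, this says that
\begin{equation}\label{eq:exchange}
\Lambda(\partial_1G,H)=-\Lambda(\partial_2G,\kappa H),\qquad\Lambda(G,\partial_1H)=-\Lambda(\kappa G,\partial_2H).
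\end{equation}

Define real Schwartz functions $g_0$ and $g_1$ by
\[ \widehat{g_1}(\xi,\eta):=\frac{\widehat{g}(\xi,\eta)}{\ang{\eta}+i\xi},\qquad\widehat{g_0}(\xi,\eta):=\ang{\eta}\,\widehat{g_1}(\xi,\eta). \]
Then $g=g_0+\partial_1g_1$, and each of $\|g_0\|_\circ$, $\|g_1\|_\circ$, $\|\partial_2g_1\|_\circ$ is at most $\|g\|_*$. We write $ag=ag_0-(\partial_1a)g_1+\partial_1(ag_1)$ and use the first identity in \eqref{eq:exchange} to obtain
\[ \Lambda(ag,bh)=\Lambda\bigl(ag_0-(\partial_1a)g_1,\,bh\bigr)-\Lambda\bigl((\partial_2a)g_1+a\,\partial_2g_1,\,\kappa bh\bigr). \]
Since $\kappa b\in\textup{C}_c^\infty(\Omega)$, four applications of \eqref{eq:circcirc} give
\begin{equation}\label{eq:starcirc}
|\Lambda(ag,bh)|\lesssim_{a,b}\|g\|_*\|h\|_\circ\quad\text{for all real }a,b\in\textup{C}_c^\infty(\Omega).
\end{equation}
Finally, decompose $h=h_0+\partial_1h_1$ in the same way. The second identity in \eqref{eq:exchange} gives
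\[ \Lambda(ag,bh)=\Lambda\bigl(ag,\,bh_0-(\partial_1b)h_1\bigr)-\Lambda\bigl(\kappa ag,\,(\partial_2b)h_1+b\,\partial_2h_1\bigr), \]
and four applications of \eqref{eq:starcirc} complete the proof.
\end{proof}

We now split the indicator function $f$ of a bounded Borel set into its vertical average and the remainder,
\[ f^\flat(x,y):=\frac12\int_{\R}f(x,t)\,e^{-|y-t|}\dd t,\qquad f^\sharp:=f-f^\flat. \]
Both functions belong to $\textup{L}^1\cap\textup{L}^2$, and
\begin{equation}\label{eq:sharp}
\widehat{f^\sharp}(\xi,\eta)=\frac{\eta^2}{1+\eta^2}\,\widehat{f}(\xi,\eta).
\end{equation}
The exponential kernel is chosen because, together with $f\geq0$, it gives
\begin{equation}\label{eq:flat}
|\partial_2f^\flat|\leq f^\flat,\qquad e^{-|y|}f^\flat(x,0)\leq f^\flat(x,y)\leq e^{|y|}f^\flat(x,0).
\end{equation}
Fix once and for all a function $\psi\in\textup{C}_c^\infty(\R)$ with $0\leq\psi\leq1$ and $\psi=1$ on $[-8,8]$. The product $\psi g$ will always mean the function $(x,y)\mapsto\psi(y)g(x,y)$.

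The next lemma concerns a single horizontal tube. Only one point $Z$ is needed at its far end.

\begin{lemma}\label{lm:tube}
Let $I$ be an interval, let $\cA\subseteq I\times\R$ be a bounded Borel set, and put $f:=\mathbf{1}_{\cA}$. Suppose that a point $Z=(x_0,y_0)$ satisfies $|y_0|\leq1$ and $1\leq|x-x_0|\leq4$ for every $x\in I$. If no two points of $\cA$ span a triangle of area $1$ with $Z$, then
\[ \area\bigl(\cA\cap(\R\times[-1,1])\bigr)\lesssim\|\psi f^\sharp\|_*. \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lm:tube}]
After a horizontal translation and possibly a reflection, we may assume that $x_0=0$ and $I\subseteq[1,4]$. Denote
\[ m:=\int_{\R}f^\flat(x,0)\dd x=\frac12\int_{\cA}e^{-|y|}\dd x\dd y,\qquad E:=\|\psi f^\sharp\|_*. \]
The area that we need to estimate is at most $2em$, so it is enough to prove $m\lesssim E$.

Fix a nonnegative $a\in\textup{C}_c^\infty((1/2,5)\times(-7,7))$ that equals $1$ on $[1,4]\times[0,6]$. Put $(\tau g)(x,y):=g(x,y+y_0)$ and
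\[ \Gamma(g,h):=\Lambda(a\,\tau g,\,a\,\tau h). \]
Since $\psi(y+y_0)=1$ on the support of $a$, we have $\Gamma(g,h)=\Gamma(\psi g,\psi h)$. Lemma \ref{lm:smoothing} then gives
\begin{equation}\label{eq:gamma}
|\Gamma(g,h)|\lesssim\|\psi g\|_*\|\psi h\|_*,
\end{equation}
uniformly in $y_0$. By the assumption on $Z$, the integrand that defines $\Gamma(f,f)$ vanishes identically, so
\begin{equation}\label{eq:vanishing}
0=\Gamma(f,f)=\Gamma(f^\flat,f^\flat)+\Gamma(f^\flat,f^\sharp)+\Gamma(f^\sharp,f^\flat)+\Gamma(f^\sharp,f^\sharp).
\end{equation}

The first term on the right has a nonnegative integrand. For $x,x'\in[1,4]$ and $s\in[0,1]$, both $xs$ and $x's+2/x$ lie in $[0,6]$. Keeping only this part of the integral and using \eqref{eq:flat}, we get
\begin{equation}\label{eq:mainterm}
\Gamma(f^\flat,f^\flat)\geq e^{-14}\int_1^4\int_1^4 f^\flat(x,0)f^\flat(x',0)\dd x\dd x'=e^{-14}m^2.
\end{equation}
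On the other hand, \eqref{eq:flat} shows that $\psi f^\flat$ and $\partial_2(\psi f^\flat)$ have $\textup{L}^1$ norms $\lesssim m$. Hence the Fourier transform of $\psi f^\flat$ is $\lesssim m\ang{\eta}^{-1}$ in absolute value, and \eqref{eq:weight} gives
\begin{equation}\label{eq:flatnorm}
\|\psi f^\flat\|_*^2\lesssim m^2\int_{\R}\ang{\eta}^{-3/2}\dd\eta\lesssim m^2.
\end{equation}
Combining \eqref{eq:gamma}--\eqref{eq:flatnorm}, we arrive at $m^2\lesssim mE+E^2$, which implies $m\lesssim E$.
\end{proof}

We proceed to average over all tubes that cross two vertical strips. For a bounded Borel set $\cA$ and a scale $\lambda>0$, define
\[ W_\lambda(\cA):=\int_{\R^2}\bigl|\widetilde{\mathbf{1}_{\cA}}(x,\eta)\bigr|^2\,w\Bigl(\frac{\eta}{\lambda}\Bigr)\dd x\dd\eta,
\qquad w(\eta):=\min\bigl\{|\eta|^3,|\eta|^{-1/2}\bigr\}. \]
Call a pair of sets \emph{avoiding} if no triangle of area $1$ has two vertices in one of them and the third vertex in the other.

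\begin{lemma}\label{lm:strips}
Let $I$ and $J$ be intervals of length $\lambda$ whose distance lies in $[\lambda,2\lambda]$. If $\cA\subseteq I\times\R$ and $\cB\subseteq J\times\R$ form an avoiding pair of bounded Borel sets, then
\[ \area(\cA)\area(\cB)\lesssim W_\lambda(\cA)^{1/2}\,W_\lambda(\cB)^{1/2}. \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lm:strips}]
The map $(x,y)\mapsto(x/\lambda,\lambda y)$ preserves areas. It turns $\widetilde{\mathbf{1}_{\cA}}(x,\eta)$ into $\lambda\widetilde{\mathbf{1}_{\cA}}(\lambda x,\lambda\eta)$, so the quantity $W_1$ of the image of $\cA$ equals $W_\lambda(\cA)$, and likewise for $\cB$. We may therefore assume that $\lambda=1$. Then $1\leq|x-x'|\leq4$ for all $x\in I$ and $x'\in J$.

Put $f:=\mathbf{1}_{\cA}$. For $p,q\in\R$ write $(T_{p,q}g)(x,y):=g(x,y+p+qx)$ and
\[ N_{\cA}(p,q):=\area\bigl(\{(x,y)\in\cA:|y-p-qx|\leq1\}\bigr),\qquad E_{\cA}(p,q):=\|\psi\,T_{p,q}f^\sharp\|_*. \]
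Define $N_{\cB}$ and $E_{\cB}$ in the same way.

Suppose that $N_{\cB}(p,q)>0$, so that some point $Z\in\cB$ lies in the tube $|y-p-qx|\leq1$. The shear $(x,y)\mapsto(x,y-p-qx)$ preserves areas and vertical strips, and $(T_{p,q}f)^\sharp=T_{p,q}f^\sharp$. Lemma \ref{lm:tube}, applied to the images of $\cA$ and $Z$, gives $N_{\cA}(p,q)\lesssim E_{\cA}(p,q)$. Symmetrically, $N_{\cA}(p,q)>0$ implies $N_{\cB}(p,q)\lesssim E_{\cB}(p,q)$. Consequently,
\begin{equation}\label{eq:pointwise}
N_{\cA}(p,q)N_{\cB}(p,q)\lesssim E_{\cA}(p,q)E_{\cB}(p,q)\quad\text{for all }(p,q)\in\R^2,
\end{equation}
the inequality being trivial when its left-hand side vanishes.

Given $(x,y)\in\cA$ and $(x',y')\in\cB$, the parameters $(p,q)$ of the tubes containing both points form a parallelogram of area $4/|x-x'|\geq1$. By Fubini's theorem,
\begin{equation}\label{eq:pairs}
\area(\cA)\area(\cB)\leq\int_{\R^2}N_{\cA}(p,q)N_{\cB}(p,q)\dd p\dd q.
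\end{equation}
In view of \eqref{eq:pointwise}, \eqref{eq:pairs}, and the Cauchy--Schwarz inequality, it remains to prove
\begin{equation}\label{eq:energy}
\int_{\R^2}E_{\cA}(p,q)^2\dd p\dd q\lesssim W_1(\cA),
\end{equation}
since the same proof then applies to $\cB$.

The Fourier transform of $\psi\,T_{p,q}f^\sharp$ at $(\xi,\eta)$ equals
\[ F_{p,q}(\xi,\eta):=\frac{1}{\sqrt{2\pi}}\int_{\R}e^{ip\theta}\,\widehat{\psi}(\eta-\theta)\,\widehat{f^\sharp}(\xi-q\theta,\theta)\dd\theta. \]
We apply Plancherel's theorem in $p$ and then substitute $\zeta=\xi-q\theta$ for the variable $q$:
\begin{align*}
\int_{\R^2}|F_{p,q}(\xi,\eta)|^2\dd p\dd q
&=\int_{\R^2}|\widehat{\psi}(\eta-\theta)|^2\,\bigl|\widehat{f^\sharp}(\xi-q\theta,\theta)\bigr|^2\dd\theta\dd q\\
&=\int_{\R^2}|\widehat{\psi}(\eta-\theta)|^2\,\bigl|\widehat{f^\sharp}(\zeta,\theta)\bigr|^2\,\frac{\textup{d}\zeta\dd\theta}{|\theta|}.
\end{align*}
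The result does not depend on $\xi$. We integrate it against the weight of the norm $\|\cdot\|_*$, using \eqref{eq:weight} for the integral in $\xi$. For the integral in $\eta$ we use
\[ \int_{\R}|\widehat{\psi}(\eta-\theta)|^2\ang{\eta}^{1/2}\dd\eta\lesssim\ang{\theta}^{1/2}, \]
which follows from \eqref{eq:peetre}. Together with \eqref{eq:sharp}, this gives
\[ \int_{\R^2}E_{\cA}(p,q)^2\dd p\dd q
\lesssim\int_{\R^2}\bigl|\widehat{f^\sharp}(\zeta,\theta)\bigr|^2\,\frac{\ang{\theta}^{1/2}}{|\theta|}\dd\zeta\dd\theta
=\int_{\R^2}\bigl|\widehat{f}(\zeta,\theta)\bigr|^2\,\frac{|\theta|^3}{\ang{\theta}^{7/2}}\dd\zeta\dd\theta. \]
Since $|\theta|^3\ang{\theta}^{-7/2}\leq w(\theta)$, Plancherel's theorem in the first variable proves \eqref{eq:energy}.
\end{proof}

It remains to sum over the strips. Let $\cA,\cB$ be an avoiding pair of measurable sets. We have to show that $\area(\cA)\area(\cB)\lesssim1$, and by inner regularity we may assume that both sets are compact. For an interval $I$ of length $|I|$, write $\cA_I:=\cA\cap(I\times\R)$ and $\cB_I:=\cB\cap(I\times\R)$.

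We use the Whitney decomposition of the complement of the diagonal. Consider the dyadic intervals $[j2^k,(j+1)2^k)$ with $j,k\in\Z$. Write $I\sim J$ if $I$ and $J$ are dyadic intervals of equal length whose closures are disjoint, but the closures of whose dyadic parents intersect. The distance between such intervals is $|I|$ or $2|I|$, and every $I$ has exactly three partners $J$. Moreover, every pair $(x,x')$ with $x\neq x'$ belongs to exactly one product $I\times J$ with $I\sim J$. Lemma \ref{lm:strips} and the Cauchy--Schwarz inequality therefore give
\begin{align}
\area(\cA)\area(\cB)&=\sum_{I\sim J}\area(\cA_I)\area(\cB_J)\nonumber\\
&\lesssim\biggl(\sum_{I}W_{|I|}(\cA_I)\biggr)^{1/2}\biggl(\sum_{J}W_{|J|}(\cB_J)\biggr)^{1/2},\label{eq:whitney}
\end{align}
where the last two sums run over all dyadic intervals.

The partial Fourier transform of $\mathbf{1}_{\cA_I}$ is the restriction of $\widetilde{\mathbf{1}_{\cA}}$ to $x\in I$, and the dyadic intervals of any fixed length partition $\R$. Also, $\sum_{k\in\Z}w(2^{-k}\eta)\lesssim1$ uniformly in $\eta\neq0$, because $w$ has power decay both at $0$ and at infinity. Hence
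\[ \sum_{I}W_{|I|}(\cA_I)=\int_{\R^2}\bigl|\widetilde{\mathbf{1}_{\cA}}(x,\eta)\bigr|^2\sum_{k\in\Z}w(2^{-k}\eta)\dd x\dd\eta\lesssim\|\mathbf{1}_{\cA}\|_{\textup{L}^2}^2=\area(\cA), \]
and the same holds for $\cB$. Now \eqref{eq:whitney} becomes
\[ \area(\cA)\area(\cB)\lesssim\bigl(\area(\cA)\area(\cB)\bigr)^{1/2}. \]
Both areas are finite, so their product is bounded by an absolute constant. This proves Theorem \ref{thm:triangles}.


\section{Proof of Theorem \ref{thm:special}}
For an integer $N\geq4$, put
\[ \delta:=\frac{2}{\sqrt{N+1/2}}<1,\qquad\varrho:=\frac{\delta^3}{200},\qquad R:=\frac{1}{4\varrho}, \]
and consider the bounded open set
\[ \cS:=\cD_R(0)\cap\bigcup_{k\in\Z^2}\cD_\varrho(\delta k). \]
The square $[-R/2,R/2]^2$ contains at least $(R/\delta-1)^2\geq R^2/(2\delta^2)$ points of $\delta\Z^2$. The disks of radius $\varrho$ around them are disjoint and lie in $\cS$. Thus,
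\[ \area(\cS)\geq\frac{\pi\varrho^2R^2}{2\delta^2}=\frac{\pi}{32\delta^2}>\frac{\pi N}{128}, \]
which can be made arbitrarily large.

Suppose that $\cS$ contains the vertices of one of the three polygons, with area $1$. We associate two vectors $u$ and $v$ with it.
\begin{itemize}
\item For an isosceles trapezoid $ABCD$ with bases $AB$ and $CD$ (rectangles included), let $u:=B+C-A-D$ and $v:=C+D-A-B$.
\item For an isosceles triangle $ABC$ with base $AB$, use the same formulas with $D=C$.
\item For a triangle $ABC$ with a right angle at $C$, let $u:=2(A-C)$ and $v:=B-C$.
\end{itemize}
In each case $u$ and $v$ are perpendicular and the product of their lengths is four times the area, so
\begin{equation}\label{eq:uv}
|\det(u,v)|=|u|\,|v|=4=\Bigl(N+\frac12\Bigr)\delta^2.
\end{equation}
Both vectors have the form $P_1+P_2-P_3-P_4$ with $P_1,\ldots,P_4\in\cS$. Consequently $|u|,|v|<4R$, and we can write
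\[ u=\delta u_0+u_1,\qquad v=\delta v_0+v_1,\qquad u_0,v_0\in\Z^2,\quad|u_1|,|v_1|<4\varrho. \]

If $u_0=0$ or $v_0=0$, then $|u|\,|v|<16\varrho R=4$, contrary to \eqref{eq:uv}. Therefore $|u|,|v|>\delta-4\varrho>\delta/2$, and \eqref{eq:uv} then forces $|u|,|v|<8/\delta$. It follows that
\[ \bigl|\det(u,v)-\delta^2\det(u_0,v_0)\bigr|\leq|u|\,|v_1|+|u_1|\,|v|+|u_1|\,|v_1|<\frac{64\varrho}{\delta}+16\varrho^2<\frac{\delta^2}{2}. \]
However, $\det(u_0,v_0)$ is an integer, while \eqref{eq:uv} places $\det(u,v)$ at distance exactly $\delta^2/2$ from $\delta^2\Z$. This contradiction proves Theorem \ref{thm:special}.


\begin{thebibliography}{99}

\bibitem{EP}
T.~F. Bloom, \emph{Erd\H{o}s Problem \#352}, \url{https://www.erdosproblems.com/352}.

\bibitem{Bou86}
J.~Bourgain, \emph{A Szemer\'{e}di type theorem for sets of positive density in $\R^k$}, Israel J. Math. \textbf{54} (1986), 307--316.

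\bibitem{BK26}
A.~Bulj and V.~Kova\v{c}, \emph{On hyperbolic corners and unit-area triangles in planar sets of large measure}, preprint (2026), arXiv:2605.30033.

\bibitem{CFG91}
H.~T. Croft, K.~J. Falconer, and R.~K. Guy, \emph{Unsolved problems in geometry}, Springer, New York, 1991.

\bibitem{Erd78}
P.~Erd\H{o}s, \emph{Set-theoretic, measure-theoretic, combinatorial, and number-theoretic problems concerning point sets in Euclidean space}, Real Anal. Exchange \textbf{4} (1978/79), 113--138.

\bibitem{Erd83}
P.~Erd\H{o}s, \emph{Some combinatorial, geometric and set theoretic problems in measure theory}, in: Measure Theory, Oberwolfach 1983, Lecture Notes in Math. 1089, Springer, 1984, 321--327.

\bibitem{Fal85}
K.~J. Falconer, \emph{On the Hausdorff dimensions of distance sets}, Mathematika \textbf{32} (1985), 206--212.

\bibitem{Gra80}
R.~L. Graham, \emph{On partitions of $\mathbb{E}^n$}, J. Combin. Theory Ser. A \textbf{28} (1980), 89--97.

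\bibitem{GIT22}
A.~Greenleaf, A.~Iosevich, and K.~Taylor, \emph{On $k$-point configuration sets with nonempty interior}, Mathematika \textbf{68} (2022), 163--190.

\bibitem{Kau68}
R.~Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika \textbf{15} (1968), 153--155.

\bibitem{Koi25}
J.~Koizumi, \emph{Isosceles trapezoids of unit area with vertices in sets of infinite planar measure}, Proc. Amer. Math. Soc. \textbf{153} (2025), 4753--4758.

\bibitem{KP24}
V.~Kova\v{c} and B.~Predojevi\'{c}, \emph{Polygons of unit area with vertices in sets of infinite planar measure}, arXiv:2412.11725 (2024).

\bibitem{Mau02}
R.~D. Mauldin, \emph{Some problems in set theory, analysis and geometry}, in: Paul Erd\H{o}s and his Mathematics, I, Bolyai Soc. Math. Stud. 11, 2002, 493--506.

\bibitem{Mau13}
R.~D. Mauldin, \emph{Some problems and ideas of Erd\H{o}s in analysis and geometry}, in: Erd\H{o}s Centennial, Bolyai Soc. Math. Stud. 25, 2013, 365--376.

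\bibitem{PP26}
E.~A. Palsson and G.~Psaromiligkos, \emph{Pinned nonempty interior and volumes of simplices}, preprint (2026), arXiv:2607.20416.

\end{thebibliography}

\end{document}
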